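\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Cut}{\mathrm{Cut}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sS}{\mathsf S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title[Exact Formulas and Regularity for Upper Ricci Bounds]{Exact Formulas and Regularity for Synthetic Upper Ricci Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

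\begin{abstract}
We study the initial rate $\vartheta(x,y)$ of decay of the Wasserstein distance between the heat flows starting in $x$ and $y$. On weighted Riemannian manifolds, Sturm showed that it equals the mean Bakry-\'Emery Ricci curvature along the connecting geodesic up to an error term. We determine $\vartheta$ exactly for all pairs of points, including the cut locus, and we find the optimal error term.
Then we remove the smoothness assumption. Every RCD$(K,N)$-space on which $\vartheta$ is locally bounded near the diagonal turns out to be a weighted Riemannian manifold of class $W^{2,p}$, for all $p<\infty$. Its Ricci tensor obeys the synthetic bounds, and an exact formula for $\vartheta$ still holds. In particular, synthetic Einstein spaces are smooth Einstein manifolds.
\end{abstract}

\maketitle

\section{Introduction and Statement of Main Results}

This paper is about the synthetic upper Ricci bounds which Sturm \cite{St} defined by means of the heat flow. We compute the underlying quantity exactly on weighted Riemannian manifolds. We also show that a finite dimensional RCD-space with such a bound has to be a weighted Riemannian manifold.

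Let us recall the setting. On a metric measure space $(X,d,m)$ which satisfies RCD$(K,\infty)$, the dual heat semigroup $\hat P_t$ and the $L^2$-Wasserstein distance $W$ are related by
\begin{equation}\label{contr}
W(\hat P_t\mu,\hat P_t\nu)\le e^{-Kt}\,W(\mu,\nu).
\end{equation}
An upper Ricci bound asks for the opposite inequality, for nearby Dirac measures and to first order in $t$. For $x\ne y$ put
$$\vartheta^+(x,y)=-\liminf_{t\to0}\frac1t\log\frac{W(\hat P_t\delta_x,\hat P_t\delta_y)}{d(x,y)}.$$
Define $\vartheta^-\le\vartheta^+$ in the same way with $\limsup$, and write $\vartheta$ if the two agree. A number $\kappa$ is a \emph{strong synthetic upper Ricci bound} if $\vartheta^*\le\kappa$ on $X$, where
$$\vartheta^*(x)=\lim_{\epsilon\to0}\ \sup\big\{\vartheta^+(y,z):\ y,z\in B_\epsilon(x),\ y\neq z\big\}.$$
There is also the relaxed rate
$$\vartheta^\flat(x,y)=\lim_{\epsilon\to0}\ \inf_{\mu,\nu}\Big[-\limsup_{t\to0}\frac1t\log\frac{W(\hat P_t\mu,\hat P_t\nu)}{W(\mu,\nu)}\Big],$$
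with $\mu,\nu$ supported in $B_\epsilon(x)$ and $B_\epsilon(y)$. On RCD$(K,N)$-spaces it coincides with a quantity $\eta(x,y)$ defined through the convexity of the entropy \cite{St}.

Consider first a weighted Riemannian manifold $(M,g,f)$, with $m=e^{-f}\vol_g$ and $\Ric_f=\Ric+\Hess f$. For a geodesic $(\gamma^a)_{a\in[0,1]}$ of length $\ell>0$, let $R(a)=\mathrm{Rm}(\,\cdot\,,\dot\gamma^a)\dot\gamma^a$ be the Jacobi operator, written in a parallel orthonormal frame. Put
$$\Ric_f(\gamma)=\frac1{\ell^2}\int_0^1\Ric_f(\dot\gamma^a,\dot\gamma^a)\,da,\qquad \sigma=\frac1{\ell^2}\max_a|R(a)|,\qquad s=\frac{\sqrt\sigma\,\ell}2 .$$
The first main result of \cite{St} (Theorem 3.1 and Remark 3.3 there) is the estimate
\begin{equation}\label{sturm}
\Ric_f(\gamma)\le\vartheta^\flat(x,y)\le\vartheta^+(x,y)\le\Ric_f(\gamma)+\sigma\tan^2 s
\end{equation}
for manifolds satisfying some RCD$(K,N)$-condition. Here $y\notin\Cut(x)$, $\gamma$ is the minimizing geodesic from $x$ to $y$, and $s<\pi/2$. Erbar, Li and Schultz \cite{ELS} obtained a version for time-dependent metrics.

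Our first theorem replaces \eqref{sturm} by an identity which covers all pairs of points. Define
$$\cD(\gamma)=\frac1{\ell^2}\inf\Big\{\int_0^1|H(a)|^2da:\ H=H^T,\ \ H'+H^2+R=0\ \text{ on }[0,1]\Big\},$$
with $\inf\emptyset=\infty$.

\begin{theorem}\label{thmA}
Let $(M,g,f)$ be a smooth, complete, connected weighted Riemannian manifold with $\Ric_f$ bounded from below, and let $x\ne y$.
\begin{itemize}
\item[(i)] If $y\notin\Cut(x)$ and $\gamma$ is the minimizing geodesic from $x$ to $y$, then the infimum $\cD(\gamma)$ is attained and
$$\vartheta^+(x,y)=\vartheta^-(x,y)=\Ric_f(\gamma)+\cD(\gamma)<\infty .$$
\item[(ii)] If $y\in\Cut(x)$, then $\vartheta^+(x,y)=\vartheta^-(x,y)=\infty$.
\item[(iii)] In both cases $\vartheta^\flat(x,y)=\min_\gamma\big[\Ric_f(\gamma)+\cD(\gamma)\big]$, where $\gamma$ runs through the minimizing geodesics from $x$ to $y$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{corA}
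If $y\notin\Cut(x)$ and $s<\pi/2$, then
$$\Ric_f(\gamma)\le\vartheta(x,y)\le\Ric_f(\gamma)+\sigma\Big(\frac{\tan s}s-1\Big).$$
The last term (read as $0$ for $s=0$) is at most one third of the error term in \eqref{sturm}. Equality holds on the left if and only if $R\equiv0$. It holds on the right for all non-antipodal pairs on every round $2$-sphere.
\end{corollary}

Off the cut locus, Veysseire \cite{Ve} has expressed the analogous rate for the $L^1$-Wasserstein distance through the second derivatives of $d$. Our proof of (i) starts from his method. The energy $\int|H|^2$ appears in the proof of \eqref{sturm}, and Li \cite{Li} used it to bound $\eta$ from below on cones.

\medskip

The second theorem, which is our principal result, needs no smooth structure to begin with. Put $c=\frac12d^2$.

\begin{theorem}\label{thmB}
Let $(X,d,m)$ be an RCD$(K,N)$-space with $N<\infty$, and let $X_0$ be the open set $\{\vartheta^*<\infty\}$.
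\begin{itemize}
\item[(i)] Harmonic charts turn each component of $X_0$ into a $\mathcal C^3$-manifold without boundary, of dimension at most $N$. On it, $d$ is locally the distance of a Riemannian metric $g$, and $m=e^{-f}\vol_g$. In these charts $g$ and $f$ belong to $W^{2,p}_{loc}$ for all $p<\infty$, and thus to $\mathcal C^{1,\alpha}_{loc}$ for all $\alpha<1$.
\item[(ii)] Almost everywhere on $X_0$,
$$K\cdot g\le\Ric_f\le\vartheta^*\cdot g.$$
\item[(iii)] For a.e.\ pair $(x,y)$ in a neighborhood of the diagonal of $X_0\times X_0$, with connecting geodesic $\gamma$,
\begin{equation}\label{exact}
\vartheta^\pm(x,y)=\Ric_f(\gamma)+\frac1{d^2(x,y)}\int_0^1|\sB-\sS|^2(x,\gamma^a)\,\frac{da}{a^2}.
\end{equation}
Here $\sB=\Hess_yc$ and $\sS=(\sC\sC^T)^{1/2}$ with $\sC=-\nabla_y\nabla_xc$.
\end{itemize}
\end{theorem}

When the upper and the lower bound agree, we obtain a complete classification.

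\begin{corollary}\label{corB}
Let $(X,d,m)$ be an RCD$(K',N)$-space with $N<\infty$, and let $K\in\R$.
\begin{itemize}
\item[(i)] It satisfies RCD$(K,\infty)$ and $\vartheta^*\le K$ if and only if it is a smooth weighted Riemannian manifold without boundary with $\Ric+\Hess f=K\cdot g$.
\item[(ii)] It satisfies RCD$(K,N)$ and $\vartheta^*\le K$ if and only if it is a smooth Riemannian manifold without boundary with $\Ric=K\cdot g$, and $m$ is a constant multiple of $\vol_g$.
\end{itemize}
\end{corollary}

Erbar and Sturm \cite{ES} proved that an RCD-cone with a strong synthetic upper Ricci bound is Euclidean. By Theorem \ref{thmB}, $\vartheta^*(x)=\infty$ at every point of any RCD$(K,N)$-space where some tangent cone is not Euclidean. Within the class of RCD$(K,N)$-spaces, this answers the question about boundary points and the conjecture about conic singularities in the introduction of \cite{Li}. For $K=0$, Corollary \ref{corB}(ii) contains the time-independent case of the conjecture in \cite{ELS} that rough Ricci flows with a dimension bound are non-collapsed.

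The closest regularity result is due to Honda and Zhang \cite{HZ}, who extend work of Anderson and Cheeger \cite{AC}. They show that RCD$(K,N)$-spaces with positive injectivity radius are weighted manifolds of class $W^{1,p}$, and that they are smooth solitons if, in addition, the Bochner identity holds. We assume neither of these properties. The proof of Theorem \ref{thmB} has two new steps. First, a bound on $\vartheta$ forces $\Delta d^2$ to be bounded (Proposition \ref{lap}), after which charts can be built along the lines of \cite{AC,HZ}. Second, $d^2\vartheta$ solves a transport equation which remains valid for $W^{1,p}$-metrics (Proposition \ref{radial}). This equation bounds the Ricci tensor.

\bigskip

\noindent{\bf Some notations.}
We put $d_x=d(x,\cdot)$. Matrices carry the Hilbert-Schmidt norm, and repeated indices are summed. The letter $C$ denotes constants which may change from line to line. On open subsets of Euclidean space we put $\cW^k=\bigcap_{1<p<\infty}W^{k,p}_{loc}$ for $k=-1,0,1,2$.

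\section{Heat Flow Asymptotics on Metric Measure Spaces}

All spaces $(X,d,m)$ are complete and separable, have more than one point, and $m$ has full support. The generator of the heat semigroup $P_t$ is denoted by $\Delta$. On weighted manifolds this is $\Delta_g-\nabla f\cdot\nabla$. For open $U\subset X$, let $\cA(U)$ be the set of locally Lipschitz functions on $U$ whose distributional Laplacian is a locally bounded function. It is closed under products and smooth compositions.

On RCD$(K,\infty)$-spaces, $\hat P_t\delta_x$ is $W$-continuous in $(t,x)\in[0,\infty)\times X$. For $t>0$ it is absolutely continuous, and $P_t$ maps bounded functions to continuous ones \cite{AGS,AGMR}.

\subsection{Tools}\label{tools}
We use the following known facts about RCD$(K,N)$-spaces, $1<N<\infty$.

\smallskip\noindent{\bf (T1)} \cite{St2,Ra,GRS}
The space is proper and geodesic. Spheres are null sets, and the doubling property and the Poincar\'e inequality hold locally uniformly. For each $x$ and a.e.\ $y$ there is a unique geodesic $(\gamma_{xy}^a)_{a\in[0,1]}$ from $x$ to $y$. The image of $m|_{B_1(x)}$ under $y\mapsto\gamma^a_{xy}$ is at most $Ca^{-N}m$.

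\smallskip\noindent{\bf (T2)} \cite{G1,MN}
We have $|\nabla d_x|=1$ a.e., and $\Delta d_x^2\le C(K,N,r)$ on $B_r(x)$ in the distributional sense. For $r<r'$ there is a cut-off function $\chi\in\cA(X)$ with $0\le\chi\le1$, with $\chi=1$ on $B_r(x)$, and with compact support in $B_{r'}(x)$.

\smallskip\noindent{\bf (T3)} \cite[Section 3.3]{G2}
Functions $w,w'\in\cA(U)$ have Hessians in $L^2_{loc}$. The function $\langle\nabla w,\nabla w'\rangle$ is locally Sobolev, with differential $\Hess w(\nabla w',\cdot)+\Hess w'(\nabla w,\cdot)$. For Lipschitz $\phi\ge0$ with compact support in $U$,
\begin{multline}\label{bochner}
\int\phi\,\big(|\Hess w|^2+K|\nabla w|^2\big)\,dm\\
\le\int\Big(-\tfrac12\langle\nabla\phi,\nabla|\nabla w|^2\rangle+\phi\,(\Delta w)^2+\Delta w\,\langle\nabla\phi,\nabla w\rangle\Big)dm .
\end{multline}
(One passes from the test functions of \cite{G2} to $\cA(U)$ via $P_t(\chi w)$, $t\to0$.) Here $K$ may be any number for which RCD$(K,\infty)$ holds.

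\smallskip\noindent{\bf (T4)} \cite{GMS}, \cite[Section 4]{AH}
If $x_k\to x$ and $r_k\to0$, then a subsequence of $\big(X,d/r_k,m/m(B_{r_k}(x_k)),x_k\big)$ converges to a pointed RCD$(0,N)$-space. We call it a \emph{blow-up at $x$}; note that the base points may move. Let $w_k$ be functions on a fixed neighborhood of $x$ with uniformly bounded Lipschitz constants and Laplacians. Then a subsequence of $(w_k-w_k(x_k))/r_k$ converges locally uniformly to a Lipschitz harmonic function on the blow-up, and the Dirichlet integrals over balls around the base points converge.

\smallskip\noindent{\bf (T5)} \cite{G3,ABS}
An RCD$(0,N)$-space which contains a line is isomorphic to $\R\times Z$, where $Z$ is a point or an RCD$(0,N-1)$-space. A harmonic function $b$ with $|\nabla b|=1$ a.e.\ is, up to a constant, the $\R$-coordinate of such a splitting.

\smallskip
We also need the moment bounds
\begin{equation}\label{moments}
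\int d_x^2\;d\hat P_t\delta_x\le Ct,\qquad\int d_x^4\;d\hat P_t\delta_x\le Ct^2\qquad(0<t\le1).
\end{equation}
On RCD$(K,N)$-spaces they hold uniformly in $x$, by the Gaussian upper bound for the heat kernel \cite{JLZ} and the Bishop-Gromov inequality.

They also hold at each point $x$ of a manifold as in Theorem \ref{thmA}. Indeed, choose a smooth $h\ge d_x^2\wedge1$ which vanishes at $x$ and is constant outside a compact set. Then $P_th(x)\le Ct$, so the median of $d_x$ under $\hat P_t\delta_x$ is $O(\sqrt t)$. Now apply the local Poincar\'e inequality $P_t(w^2)-(P_tw)^2\le Ct\,P_t|\nabla w|^2$, see \cite[Theorem 4.7.2]{BGL}, first to $w=d_x\wedge L$ and then to its square, and let $L\to\infty$.

\subsection{Relaxation and Second Order Expansion}

\begin{lemma}\label{relax}
On an RCD$(K,\infty)$-space, $\vartheta^\flat$ is the lower semicontinuous envelope of $\vartheta^-$ off the diagonal.
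\end{lemma}

\begin{proof}
Testing with Dirac measures shows that $\vartheta^\flat$ is at most the envelope. Conversely, assume $\vartheta^-\ge\kappa$ on $B_\epsilon(x)\times B_\epsilon(y)$, where $2\epsilon<d(x,y)$. Let $q$ be an optimal coupling of measures $\mu,\nu$ supported in these balls. By convexity of $W^2$,
$$\frac{W^2(\hat P_t\mu,\hat P_t\nu)-W^2(\mu,\nu)}t\le\int\frac{W^2(\hat P_t\delta_{x'},\hat P_t\delta_{y'})-d^2(x',y')}t\,dq(x',y').$$
The integrand is bounded from above by \eqref{contr}. By Fatou's lemma, the upper limit of the right side is at most $-2\kappa W^2(\mu,\nu)$. Hence $\vartheta^\flat(x,y)\ge\kappa$.
\end{proof}

A \emph{normalized chart at $x$} is a map $u:X\to\R^n$ with the following properties. Its components belong to $\cA(X)$ and have compact support. It maps a neighborhood of $x$ bi-Lipschitz onto a neighborhood of $u(x)=0$. The functions $\Delta u^i$ and $G^{ij}=\langle\nabla u^i,\nabla u^j\rangle$ have versions which are continuous at $x$, and $G^{ij}(x)=\delta^{ij}$.

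The next lemma adapts the computation of \cite{Ve} to the cost $c$ and to charts of low regularity.

\begin{lemma}\label{expansion}
Let $x\ne y$ be points of an RCD$(K,\infty)$-space at which \eqref{moments} holds, with normalized charts $u,v:X\to\R^n$. Assume that, as $(x',y')\to(x,y)$,
$$c(x',y')=c(x,y)+\alpha\cdot u+\beta\cdot v+\tfrac12\sA u\cdot u+\tfrac12\sB v\cdot v-\sC u\cdot v+o(|u|^2+|v|^2),$$
where $u=u(x')$ and $v=v(y')$. Then, with $\sS=(\sC\sC^T)^{1/2}$,
$$d^2(x,y)\,\vartheta^\pm(x,y)=2\tr\sS-\tr\sA-\tr\sB-\alpha\cdot\Delta u(x)-\beta\cdot\Delta v(y).$$
\end{lemma}

\begin{proof}
Put $\mu_t=\hat P_t\delta_x$ and $\nu_t=\hat P_t\delta_y$. For compactly supported $h\in\cA(X)$ we have $\int h\,d\mu_t=h(x)+\int_0^t\!\int\Delta h\,d\mu_\tau\,d\tau$. Thus
$$\int u\,d\mu_t=t\,\Delta u(x)+o(t),\qquad\int u^iu^j\,d\mu_t=2t\,\delta^{ij}+o(t).$$
Fix $\zeta\in\R^n$ and put $\xi=\zeta/\sqrt{2t}$ and $\varphi(\tau)=\int e^{i\xi\cdot u}d\mu_\tau$. From $\Delta e^{i\xi\cdot u}=(i\xi\cdot\Delta u-G\xi\cdot\xi)e^{i\xi\cdot u}$ we get $\varphi'=-|\xi|^2\varphi+o(1/t)$, uniformly on $(0,t]$. Hence $\varphi(t)\to e^{-|\zeta|^2/2}$. So the law of $u/\sqrt{2t}$ under $\mu_t$ tends to the standard Gaussian. Since the second moments converge, it does so in the Wasserstein distance. The same is true for $v$ and $\nu_t$.

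For each $\epsilon>0$, the remainder in the expansion of $c$ is bounded on all of $X\times X$ by
$$\epsilon\big(d_x^2(x')+d_y^2(y')\big)+C_\epsilon\big(d_x^4(x')+d_y^4(y')\big).$$
By \eqref{moments} its integral is $o(t)$, uniformly over all couplings $q$ of $\mu_t$ and $\nu_t$. It therefore suffices to show
$$\sup_q\int\sC u\cdot v\,dq=2t\tr\sS+o(t).$$
The inequality $\le$ follows from the singular value decomposition of $\sC$ and the Cauchy-Schwarz inequality. For $\ge$, write $\sC=\sS O$ with $O$ orthogonal. The laws of $Ou/\sqrt{2t}$ and $v/\sqrt{2t}$ have the same Wasserstein limit. So the gluing lemma provides couplings with $\int|Ou-v|^2dq=o(t)$. For these, $\int\sC u\cdot v\,dq=\int\sS v\cdot v\,d\nu_t+o(t)=2t\tr\sS+o(t)$.
\end{proof}

\section{Exact Formulas for Weighted Riemannian Manifolds}

\subsection{The Rate for Arbitrary Pairs of Points}
Vector fields along a geodesic $\gamma$ are written in a parallel orthonormal frame. The index form is $I(V,V)=\int_0^1(|V'|^2-RV\cdot V)\,da$.

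\begin{proof}[Proof of Theorem \ref{thmA}]
{\bf (i) Off the cut locus.}
Here $c$ is smooth near $(x,y)$. Apply Lemma \ref{expansion} to normal coordinates, cut off away from $x$ and $y$. Then $\alpha=-\dot\gamma^0$, $\beta=\dot\gamma^1$, $\Delta u(x)=-\nabla f(x)$ and $\Delta v(y)=-\nabla f(y)$. Hence
$$\ell^2\vartheta^\pm(x,y)=2\tr\sS-\tr\sA-\tr\sB+\int_0^1\Hess f(\dot\gamma^a,\dot\gamma^a)\,da .$$
It remains to prove that
\begin{equation}\label{riccati}
2\tr\sS-\tr\sA-\tr\sB\le\int_0^1\big(\tr R+|H|^2\big)\,da
\end{equation}
for each symmetric solution $H$ of the Riccati equation, with equality for one of them.

From now on $u,v$ denote vectors. By the second variation formula, the Jacobi field $J$ with $J(0)=u$ and $J(1)=v$ satisfies
$$I(J,J)=\sA u\cdot u+\sB v\cdot v-2\,\sC u\cdot v ,$$
and it minimizes $I$ among all fields with these boundary values. Polarization and integration by parts give $J'(0)=-\sA u+\sC^Tv$. Taking $u=0$, we see that $\sC$ is invertible. Thus $\sC=\sS O$ with $\sS$ positive definite and $O$ orthogonal.

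Let $\mathbf J$ be the matrix Jacobi field with $\mathbf J(0)=\mathrm{Id}$ and $\mathbf J(1)=O$. For each symmetric solution $H$ and each field $V$,
$$I(V,V)=\int_0^1|V'-HV|^2da+\big[HV\cdot V\big]_0^1 .$$
Summing this over the columns of $\mathbf J$ yields
$$\tr\sA+\tr\sB-2\tr\sS=\int_0^1|\mathbf J'-H\mathbf J|^2da+\tr H(1)-\tr H(0).$$
Since $\tr H'=-|H|^2-\tr R$, this proves \eqref{riccati}, with equality if $\mathbf J'=H\mathbf J$.

We claim that $\mathbf J(a)$ is invertible for all $a$. Suppose that $J=\mathbf Ju$ with $u\neq0$ vanishes at some $b\in(0,1)$, and put $v=Ou$. The minimizing property, applied to the fields $1_{[0,b]}J$ and $1_{[b,1]}J$, gives $I(J,J)\ge\sA u\cdot u+\sB v\cdot v$. This contradicts $\sC u\cdot v=\sS v\cdot v>0$.

Thus $H=\mathbf J'\mathbf J^{-1}$ solves the Riccati equation on $[0,1]$. Its initial value $H(0)=-\sA+O^T\sS O$ is symmetric, hence so is $H$. This $H$ gives equality in \eqref{riccati}.

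\smallskip
{\bf (ii) On the cut locus.}
We use a barrier version of the fact that $c$ is not semiconvex at the cut locus, cf.\ \cite{CMS}. Let $\phi$ be smooth, with $\phi\ge c$ near $(x,y)$ and with equality at $(x,y)$. We may assume that $\phi$ has compact support. Then $c(x',y')\le\phi(x',y')+C(d_x^4(x')+d_y^4(y'))$ everywhere. The product coupling and \eqref{moments} give
$$\tfrac12W^2(\hat P_t\delta_x,\hat P_t\delta_y)\le c(x,y)+t\,(\Delta_x+\Delta_y)\phi(x,y)+o(t).$$
So it suffices to find such barriers $\phi_L$ with $(\Delta_x+\Delta_y)\phi_L(x,y)\to-\infty$ as $L\to\infty$.

Suppose first that there are two minimizing geodesics, with midpoints $z_1,z_2$. The functions $\psi_i(x',y')=d^2(x',z_i)+d^2(z_i,y')$ are smooth near $(x,y)$. They are barriers, and their gradients at $(x,y)$ differ. Take $\phi_L=\frac12(\psi_1+\psi_2)-L(\psi_1-\psi_2)^2$, which dominates $\psi_1\wedge\psi_2$ near $(x,y)$.

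Otherwise the minimizing geodesic $\gamma$ carries a Jacobi field $J\not\equiv0$ with $J(0)=J(1)=0$. Put $V(a)=(1-a)u+av$ and
$$\lambda(u,v)=I(V,J)=J'(1)\cdot v-J'(0)\cdot u .$$
This is a nonzero linear form. Let $\phi_L(\exp_xu,\exp_yv)$ be the energy $\frac12\int_0^1|\dot\omega^a|^2da$ of the curve $\omega^a=\exp_{\gamma^a}\big(V(a)-L\lambda(u,v)J(a)\big)$. This is a barrier. Since $I(J,J)=0$, the variation formulas give
$$\phi_L=c(x,y)+\dot\gamma^1\cdot v-\dot\gamma^0\cdot u+\tfrac12I(V,V)-L\,\lambda(u,v)^2+o(|u|^2+|v|^2),$$
and the claim follows.

\smallskip
{\bf (iii) The relaxed rate.}
We use Lemma \ref{relax}. Let $\gamma$ be any minimizing geodesic from $x$ to $y$. For $b<1$ we have $\gamma^b\notin\Cut(x)$. If $H$ solves the Riccati equation along $\gamma$, then $bH(b\,\cdot)$ solves it along $\gamma_b=(\gamma^{ba})_{a\in[0,1]}$. Thus $\cD(\gamma_b)\le\cD(\gamma)/b$. Letting $b\to1$ in (i) gives $\vartheta^\flat(x,y)\le\Ric_f(\gamma)+\cD(\gamma)$.

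Conversely, let $(x_k,y_k)\to(x,y)$ with $\vartheta(x_k,y_k)\to\vartheta^\flat(x,y)<\infty$. By (ii) we may assume $y_k\notin\Cut(x_k)$. Along a subsequence, the connecting geodesics and their frames converge to a minimizing geodesic $\gamma$ from $x$ to $y$ with a parallel frame. The optimal solutions $H_k$ are bounded in $L^2$. By the Riccati equation the $H_k'$ are bounded in $L^1$. Hence the $H_k$ are uniformly bounded, and then uniformly Lipschitz. A subsequence converges uniformly to a symmetric solution along $\gamma$. Therefore $\Ric_f(\gamma)+\cD(\gamma)\le\vartheta^\flat(x,y)$.
\end{proof}

\subsection{The Optimal Error Term}

\begin{proof}[Proof of Corollary \ref{corA}]
Since the infimum is attained, $\cD(\gamma)=0$ holds if and only if $H\equiv0$ is a solution, that is, if and only if $R\equiv0$.

For the upper bound we take, as in \cite{St}, the solution with $H(\frac12)=0$. From $|H'|\le|H|^2+4s^2$ we see that it exists on $[0,1]$ and that $|H(a)|\le2s\tan(2s|a-\frac12|)$. Consequently
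$$\cD(\gamma)\le\frac\sigma s\int_0^s\tan^2r\,dr=\sigma\Big(\frac{\tan s}s-1\Big).$$
As $\tan r\le\frac rs\tan s$ on $[0,s]$, this is at most $\frac\sigma3\tan^2s$.

On the $2$-sphere of curvature $\sigma$ we have $\sA=\sB=\mathrm{diag}(1,2s\cot2s)$ and $\sS=\mathrm{diag}(1,2s/\sin2s)$. Hence $\ell^2\vartheta=4s\tan s$, that is, $\vartheta=\sigma\tan(s)/s$, while $\Ric(\gamma)=\sigma$.
\end{proof}

\section{From Upper Ricci Bounds to Charts}

In this section and the next, $(X,d,m)$ is an RCD$(K,N)$-space and $o\in X$ is a point with $\vartheta^*(o)<\infty$. We fix a ball $U_0$ around $o$ and a number $\kappa$ with
\begin{equation}\label{twosided}
K\le\vartheta^-(x,y)\le\vartheta^+(x,y)\le\kappa\qquad(x,y\in U_0,\ x\ne y).
\end{equation}
The lower bound comes from \eqref{contr}.

\subsection{The Laplacian of the Squared Distance}

\begin{proposition}\label{lap}
There are a ball $U\subset U_0$ around $o$ and a constant $\Lambda$ such that $d_x^2\in\cA(U)$ and $|\Delta d_x^2|\le\Lambda$ on $U$ for all $x\in U$.
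\end{proposition}

The limits in \eqref{twosided} are not assumed to be uniform in $x,y$. Uniformity will come from a maximum principle. For related results on pointwise heat flow bounds and distributional Laplacian bounds see \cite{GMSe}.

\begin{proof}
{\bf (i) A pointwise bound.}
Let $\chi$ be a cut-off function as in (T2), supported in $U_0$ and equal to $1$ on a smaller ball $U$. On $X\times X$ put
$$\Xi(x,y)=\chi(x)\chi(y),\qquad F=\Xi\,d^2,\qquad Q_t=P_t^xP_t^y ,$$
where the superscript indicates the variable on which the semigroup acts. Let $z=(x,y)$ with $F(z)>0$. The product coupling shows $Q_td^2(z)\ge W^2(\hat P_t\delta_x,\hat P_t\delta_y)$. By \eqref{twosided},
$$\limsup_{t\to0}\tfrac1t\big(Q_td^2-d^2\big)(z)\ge-2\kappa\,d^2(z).$$
At the point $z$ we have
$$Q_tF-F=\Xi\,(Q_td^2-d^2)+d^2\,(Q_t\Xi-\Xi)+Q_t\big[(\Xi-\Xi(z))(d^2-d^2(z))\big].$$
The second term is $O(t)$ because $\Delta\chi$ is bounded. The third is $O(t)$ by \eqref{moments}, since the expression in brackets is bounded in modulus by $C(d_x^2(x')+d_y^2(y'))$. Both bounds are uniform in $z$. So there is $C_1\geq0$ with
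\begin{equation}\label{ptw}
\limsup_{t\to0}\tfrac1t(Q_tF-F)(z)>-C_1\qquad\text{whenever }F(z)>0 .
\end{equation}

{\bf (ii) A uniform bound.}
We claim that $Q_tF\ge F-C_1t$ for $t\in[0,1]$. Otherwise the continuous function $F(z)-Q_tF(z)-C_1t$ has a supremum $\delta>0$ on $X^2\times[0,1]$. As $F$ is nonnegative with compact support, the supremum is attained at some $(z,t)$ with $F(z)>0$ and $t>0$. For $0<\tau<t$ we have $F\le Q_{t-\tau}F+C_1(t-\tau)+\delta$ everywhere. Applying $Q_\tau$ gives
$$Q_\tau F(z)\le Q_tF(z)+C_1(t-\tau)+\delta=F(z)-C_1\tau ,$$
which contradicts \eqref{ptw}.

\smallskip
{\bf (iii) Separating the variables.}
By (T2) and the product rule, the distributional Laplacian of $F(\cdot,y)$ is bounded from above by a constant $C_2$ independent of $y$. Thus $P_t^xF\le F+C_2t$, and by symmetry $P_t^yF\le F+C_2t$. Together with (ii) this gives
$$F-C_1t\le P_t^yP_t^xF\le P_t^yF+C_2t .$$
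Hence $h=F(x,\cdot)$ satisfies $\|P_th-h\|_\infty\le\Lambda t$ with $\Lambda=C_1+C_2$. Dividing by $t$ and letting $t\to0$, we get $|\int\langle\nabla h,\nabla\phi\rangle\,dm|\le\Lambda\int|\phi|\,dm$ for all Lipschitz $\phi$ with compact support. So $|\Delta h|\le\Lambda$. Finally, $h=d_x^2$ on $U$ if $x\in U$.
\end{proof}

By the chain rule, $d_x\in\cA(U\setminus\{x\})$ with $|\Delta d_x|\le(\Lambda+2)/(2d_x)$ for all $x\in U$.

\subsection{Extension of Geodesics and Blow-Ups}

\begin{proposition}\label{blow}
\begin{itemize}
\item[(i)] If $x,y\in U$ are distinct and $\bar B_r(y)\subset U$, then there is a point $z$ with $d(y,z)=r$ and $d(x,z)=d(x,y)+r$.
\item[(ii)] There is an integer $n\in[1,N]$ such that every blow-up at every point of $U$ is $\R^n$ with a multiple of Lebesgue measure.
\end{itemize}
\end{proposition}

\begin{proof}
(i) For $0<\lambda<1$ let $z$ maximize $d_x-\lambda d_y$ on $\bar B_r(y)$. The maximum is at least $d(x,y)>0$, so $z\ne x$. Suppose that $d(y,z)<r$. Then $d_x-d_x(z)\le\lambda d_z$ near $z$. Blow up with fixed base point $z$. By (T4), $d_x$ gives rise to a harmonic function $b$ with $|\nabla b|=1$. It vanishes at the base point and is at most $\lambda$ times the distance from it. By (T5) this is impossible. Hence $d(y,z)=r$ and $d(x,z)\ge d(x,y)+\lambda r$. Let $\lambda\to1$ and use compactness.

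(ii) Let $p\ne q$ be points of a blow-up $Z$ at a point of $U$, and let $p_k,q_k\in X$ approximate them. Using (i) twice, we extend a geodesic from $p_k$ to $q_k$ by a fixed length at both ends so that it remains minimizing. In the limit we obtain a line through $p$ and $q$.

By (T5), $Z=\R^j\times Z'$ where $1\le j\le N$ and $Z'$ contains no line. A line through two points of $\{0\}\times Z'$ stays in that set. Hence $Z'$ is a point.

It remains to see that $j$ is always the same. Let $D\subset U$ be a closed ball around $o$. By compactness and by what we have just proved, there is $r_0>0$ such that on $D\times(0,r_0)$ the ratio $m(B_{2r}(x))/m(B_r(x))$ stays within distance $\frac12$ of the set $\{2,4,8,\dots\}$. This ratio is continuous in $(x,r)$, and $D\times(0,r_0)$ is connected. So it stays near a single value $2^n$, and $j=n$.
\end{proof}

\subsection{Harmonic Charts}

Under an injectivity radius assumption, the following statement is due to Honda and Zhang \cite{HZ}. We give a complete proof from Propositions \ref{lap} and \ref{blow}. The plan and the Hessian estimate in step (i) are taken from \cite{HZ}. The use of the eikonal equation in step (iv) goes back to \cite{AC}.

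\begin{proposition}\label{chart}
There is a bi-Lipschitz map $u$ with harmonic components from an open neighborhood $V\subset U$ of $o$ onto an open subset of $\R^n$. Identifying $V$ with its image, we have:
\begin{itemize}
\item[(a)] The matrix $g^{ij}=\langle\nabla u^i,\nabla u^j\rangle$ is positive definite and of class $\cW^1$, and $m=\rho\,dz$ with $0<\rho\in\cW^1$. For $\phi,\psi\in W^{1,2}_{loc}$ we have $\langle\nabla\phi,\nabla\psi\rangle=g^{ij}\partial_i\phi\,\partial_j\psi$.
\item[(b)] With $g=(g^{ij})^{-1}$, the ratio $|y-z|_{g(x)}/d(y,z)$ tends to $1$ as $y,z\to x\in V$.
\item[(c)] If $w\in\cW^1$ and $\Delta w\in\cW^0$ on an open subset of $V$, then $w\in\cW^2$ and $\Delta w=g^{ij}\partial_{ij}w$ there.
\end{itemize}
\end{proposition}

\begin{proof}
{\bf (i) Continuity of angles.}
Fix $r$ with $\bar B_{3r}(o)\subset U$. For $p\in U\setminus B_{2r}(o)$, the function $w=d_p$ satisfies $|\nabla w|=1$ and $|\Delta w|\le C$ on $B_r(o)$. Insert a Lipschitz cut-off function into \eqref{bochner}. This shows that the mean of $|\Hess w|^2$ over $B_\tau(x)$ is at most $C/\tau$, for $x\in B_{r/2}(o)$ and $\tau<r/4$.

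For two such functions $w,w'$, (T3) and the Poincar\'e inequality now bound the mean oscillation of $\langle\nabla w,\nabla w'\rangle$ on $B_\tau(x)$ by $C\sqrt\tau$. By the usual telescoping argument, $\langle\nabla w,\nabla w'\rangle$ is $\frac12$-H\"older continuous near $o$. The neighborhood and the H\"older constant do not depend on $w,w'$.

Let $\xi_l$, $1\le l\le n(n+1)/2$, be the vectors $e_1,\dots,e_n$, followed by the vectors $(e_i+e_j)/\sqrt2$ with $i<j$. The matrices $\xi_l\otimes\xi_l$ form a basis of the symmetric matrices. Take a blow-up $\R^n$ with fixed base point $o$, and points $q_{l,k}\in X$ which approximate $-\xi_l$. By Proposition \ref{blow}(i) there are points $p_{l,k}$ with
$$d(q_{l,k},p_{l,k})=2r,\qquad d(o,p_{l,k})=d(o,q_{l,k})+2r .$$
Put $w_{l,k}=d(p_{l,k},\cdot)$. In the blow-up these functions give rise to a $1$-Lipschitz harmonic function on $\R^n$, which is necessarily linear. It takes the value $-1$ at $-\xi_l$, so it is $z\mapsto\xi_l\cdot z$. By (T4) and the uniform H\"older bound, $\langle\nabla w_{l,k},\nabla w_{l',k}\rangle(o)\to\xi_l\cdot\xi_{l'}$.

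Fix a large $k$ and put
$$w_l=w_{l,k},\quad u=(w_1,\dots,w_n),\quad G^{ij}=\langle\nabla u^i,\nabla u^j\rangle,\quad b^i=\Delta u^i,$$
and $\zeta_l=G^{-1}\big(\langle\nabla u^i,\nabla w_l\rangle\big)_{i}$. On a small ball $V$ around $o$, the matrix $G$ is uniformly positive definite and the $\zeta_l\otimes\zeta_l$ form a basis of the symmetric matrices at each point.

\smallskip
{\bf (ii) The map $u$ is a chart.}
In any blow-up at $x\in V$, the map $u$ gives rise to a linear map $L:\R^n\to\R^n$ with $LL^T=G(x)$. Given $y_k\ne z_k$ tending to $x$, blow up with base points $y_k$ and scales $d(y_k,z_k)$. This yields
$$|u(y_k)-u(z_k)|_{G(x)^{-1}}\big/d(y_k,z_k)\to1 .$$
Thus $u$ has property (b), and it is bi-Lipschitz after shrinking $V$.

It is also open. Let $\bar B_\tau(x)\subset V$ and let $\xi$ be close to $u(x)$. By the bi-Lipschitz bound, $|u-\xi|$ attains its minimum over $\bar B_\tau(x)$ at a point of $B_\tau(x)$. The blow-up of $u$ at that point is surjective, so the minimum is $0$. From now on we identify $V$ with $u(V)$.

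\smallskip
{\bf (iii) The measure.}
By the chain rule, $\int G^{ij}\partial_j\phi\,dm=-\int b^i\phi\,dm$ for $\phi\in\mathcal C_c^\infty(V)$. Let $\phi$ be supported in a Euclidean ball $D_\tau(z)$. Freezing $G$ at $z$ gives
$$\Big|\int\partial_j\phi\,dm\Big|\le C\big(\sqrt\tau\,\|\partial\phi\|_\infty+\|\phi\|_\infty\big)\,m(D_\tau(z)).$$
Let $\psi_\tau=\tau^{-n}\psi(\cdot/\tau)$ be the standard mollifier and put $\rho_\tau=\psi_\tau*m$. By doubling, $m(D_\tau(z))\le C\tau^n\rho_\tau(z)$. Moreover $\partial_\tau\psi_\tau(\xi)=-\partial_j\big(\xi_j\psi_\tau(\xi)/\tau\big)$. The previous estimate therefore yields
$$|\partial_\tau\log\rho_\tau|\le C\tau^{-1/2},$$
locally uniformly in $V$. So $\log\rho_\tau$ converges locally uniformly as $\tau\to0$, and $m=\rho\,dz$ with $\rho$ positive and continuous. By mollification, the chain rule $\langle\nabla\phi,\nabla\phi'\rangle=G^{ij}\partial_i\phi\,\partial_j\phi'$ now extends to $W^{1,2}_{loc}$.

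\smallskip
{\bf (iv) Sobolev regularity.}
The equation $\Delta w=h$ now reads $\partial_i(\rho G^{ij}\partial_jw)=\rho h$. In particular $\partial_i(\rho G^{ij})=\rho b^j$, and therefore
$$\Delta w=G^{ij}\partial_{ij}w+b^j\partial_jw\qquad\text{for }w\in W^{2,2}_{loc}.$$
Let $w\in\cW^1$ with $\Delta w=h\in\cW^0$, let $p>n$, and let $D$ be a small Euclidean ball. As $G$ is continuous and $b$ is bounded, there is $\tilde w\in W^{2,p}_{loc}(D)\cap\mathcal C(\bar D)$ with $\Delta\tilde w=h$ in $D$ and $\tilde w=w$ on $\partial D$ \cite[Corollary 9.18]{GT}. The weak maximum principle for the divergence form equation gives $\tilde w=w$. Hence $w\in\cW^2$.

This applies to the $w_l$, so $\zeta_l=\partial w_l\in\cW^1$. The eikonal equations $G\zeta_l\cdot\zeta_l=1$ form an invertible linear system for $G$. Thus $G\in\cW^1$. Then $\partial_i(\rho G^{ij})=\rho b^j$ gives $G^{ij}\partial_i\rho=\rho\,(b^j-\partial_iG^{ij})$, and so $\rho\in\cW^1$.

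\smallskip
{\bf (v) Harmonic coordinates.}
On $D_\tau(o)$ solve $\Delta v^j=-b^j$ with zero boundary values. Rescaling to the unit ball and using \cite[Theorems 9.1, 9.13, 9.15]{GT} gives $\|\partial v\|_\infty\le C\tau$. For small $\tau$, the map $z\mapsto z+v(z)$ is thus a $\mathcal C^1$-diffeomorphism near $o$. It is of class $\cW^2$ and has harmonic components. This change of coordinates preserves (a) and (b). In the new chart, (c) follows from step (iv) with $b=0$.
\end{proof}

\section{Ricci Bounds in Harmonic Charts}

We work in the chart $V$ of Proposition \ref{chart} and define $f\in\cW^1$ by $\rho=e^{-f}\sqrt{\det g}$. The Christoffel symbols belong to $\cW^0$. So the classical coordinate formula defines $\Ric_f$ as a tensor with coefficients in $\cW^{-1}$.

Multiplication is continuous on $\cW^1\times\cW^k\to\cW^k$ for $k=-1,0,1$, and on $\cW^0\times\cW^0\to\cW^0$. By mollifying $g$, $f$ and $w$, we see that Bochner's identity
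\begin{equation}\label{identity}
\tfrac12\Delta|\nabla w|^2=|\Hess w|^2+\langle\nabla w,\nabla\Delta w\rangle+\Ric_f(\nabla w,\nabla w)
\end{equation}
holds in $\cW^{-1}$ for all $w\in\cW^2$. Here $\Delta=\rho^{-1}\partial_i(\rho g^{ij}\partial_j)$.

\subsection{A Transport Equation for the Rate}

Let $E_1,\dots,E_n$ be the orthonormal frame of class $\cW^1$ obtained from the coordinate frame by the Gram-Schmidt process. On $V\times V$ put
$$Y=\nabla_yc,\qquad\sB_{ij}=\Hess_yc\,(E_i,E_j),\qquad\sC_{ij}=-E_i^yE_j^xc,\qquad\sS=(\sC\sC^T)^{1/2},$$
$$\Psi=2\tr\sS-\Delta_xc-\Delta_yc .$$
We regard $Y$ as a vector field which differentiates in the variable $y$. The next lemma shows that $Y\in\cW^1$ and $\sB,\sC,\Psi\in\cW^0$.

\begin{lemma}\label{creg}
\begin{itemize}
\item[(i)] $c\in\cW^2(V\times V)$.
\item[(ii)] $\partial_yc(x,y)=g(y)(y-x)+o(|y-x|)$, locally uniformly in $V$.
\item[(iii)] $\Psi=d^2\vartheta^\pm$ a.e.\ on $V\times V$. In particular, $|\Psi|\le Cd^2$.
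\end{itemize}
\end{lemma}

\begin{proof}
(i) By Propositions \ref{lap} and \ref{chart}(c), $c(x,\cdot)\in\cW^2$ and $|g^{ij}\partial_{ij}c(x,\cdot)|\le\Lambda$. The interior estimate \cite[Theorem 9.11]{GT} bounds $c(x,\cdot)$ in $W^{2,p}_{loc}$, uniformly in $x$. The same holds with the variables interchanged. So the Euclidean Laplacian of $c$ in all $2n$ variables belongs to $\cW^0$, and hence $c\in\cW^2$.

(ii) Let $x_k\to x\in V$ and $\epsilon_k\to0$. By the same estimate, the functions $z\mapsto\epsilon_k^{-2}c(x_k,x_k+\epsilon_kz)$ are bounded in $W^{2,p}$ on every ball. So they are precompact in $\mathcal C^1_{loc}$. By Proposition \ref{chart}(b) their limit is $\frac12|z|^2_{g(x)}$, and the gradients converge as well.

(iii) Functions in $W^{2,p}$ with $p>2n$ have a second order Taylor expansion at a.e.\ point, with the weak derivatives as coefficients. At such a point $(x,y)$ apply Lemma \ref{expansion}. As normalized charts take affine images of the harmonic chart, multiplied by cut-off functions from (T2). Their Laplacians vanish near $x$ and $y$. By Proposition \ref{chart}(c), the traces of the pure second derivatives are $\Delta_xc$ and $\Delta_yc$. The bound on $\Psi$ follows from \eqref{twosided}.
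\end{proof}

We shall use the commutator lemma of DiPerna and Lions \cite[Lemma II.1]{DL} in the following form. If $Y\in\cW^1$, $h\in\cW^0$ and $Yh\in L^1_{loc}$, then the mollifications $h_\epsilon$ satisfy
\begin{equation}\label{commutator}
Yh_\epsilon\to Yh\quad\text{in }L^1_{loc}.
\end{equation}

\begin{proposition}\label{radial}
In the sense of distributions on $V\times V$,
\begin{equation}\label{transport}
Y\Psi-\Psi=\Ric_f(Y,Y)+|\sB-\sS|^2 ,
\end{equation}
where $\Ric_f$ is taken in the variable $y$.
\end{proposition}

\begin{proof}
Put $q=\frac12|\nabla_yc|^2$, and let $\omega$ be the skew-symmetric matrix $\omega_{ik}=\langle\nabla_YE_i,E_k\rangle$. For smooth $g,f$ and an arbitrary smooth function $c$, differentiation gives
\begin{align*}
\Delta_yq&=Y\Delta_yc+|\sB|^2+\Ric_f(Y,Y),\\
\Delta_xq&=Y\Delta_xc+|\sC|^2,\\
-E_i^yE_j^xq&=(Y\sC+\sB\sC-\omega\sC)_{ij}.
\end{align*}
The first line is \eqref{identity}. For the third, put $h=E_j^xc$. Then $E_j^xq=\langle Y,\nabla_yh\rangle$, and the derivative of this in the direction $E_i^y$ is
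$$\sB_{ik}E_kh+\langle\nabla_Y\nabla_yh,E_i\rangle=\sB_{ik}E_kh+Y(E_ih)-\omega_{ik}E_kh .$$
Each term in the three identities, as an element of $\cW^{-1}$, depends continuously on $g,f\in\cW^1$ and $c\in\cW^2$. So they hold in our situation. There $q=c$ by (T2), and we obtain
\begin{gather}
Y(\Delta_xc+\Delta_yc)=\Delta_xc+\Delta_yc-|\sB|^2-|\sS|^2-\Ric_f(Y,Y),\label{t1}\\
Y\sC=(\mathrm{Id}-\sB+\omega)\,\sC .\label{t2}
\end{gather}

For $\delta>0$, the function $\beta_\delta(\sC)=\tr(\sC\sC^T+\delta)^{1/2}$ is smooth with bounded derivative. The right side of \eqref{t2} belongs to $\cW^0$. So \eqref{commutator} justifies the chain rule, which gives
$$Y\beta_\delta(\sC)=\tr\big[(\mathrm{Id}-\sB+\omega)\,\sS^2(\sS^2+\delta)^{-1/2}\big].$$
Let $\delta\to0$. By dominated convergence and since $\tr(\omega\sS)=0$, we get $Y\tr\sS=\tr\sS-\tr(\sB\sS)$. Subtracting \eqref{t1} from twice this identity yields \eqref{transport}.
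\end{proof}

\subsection{The Regularity Theorem}

\begin{proof}[Proof of Theorem \ref{thmB}]
The set $X_0$ is open since $\vartheta^*$ is upper semicontinuous. All assertions are local, so we continue to work near $o\in X_0$.

\smallskip
{\bf (i) The lower Ricci bound.}
Apply \eqref{bochner} and \eqref{identity} to the harmonic functions $w=\xi\cdot u$, $\xi\in\R^n$. On the vector fields $\nabla u^i$, the Hessian of (T3) agrees with the Riemannian one, because both are symmetric and obey the product rule of (T3). So the norm of the former dominates the norm of the latter. We conclude that the distributions
$$T^{ij}=\rho\cdot(\Ric_f-Kg)(\nabla u^i,\nabla u^j)$$
satisfy $T^{ij}\xi_i\xi_j\ge0$ for all $\xi$. Hence they form a positive semidefinite matrix of Radon measures.

\smallskip
{\bf (ii) The Ricci tensor is locally bounded.}
By \eqref{transport},
$$T^{ij}(y)\,\partial_{y_i}c\;\partial_{y_j}c\le\rho(y)\,\big(Y\Psi-\Psi-Kd^2\big).$$
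On the left, the product in $\cW^{-1}$ agrees with the product of a measure and a continuous function. Indeed, mollifications of $\cW^1$-functions converge both in $\cW^1$ and locally uniformly.

Test this inequality with
$$\zeta(x,y)=\epsilon^{-n-2}\,\phi(y)\,\psi\Big(\frac{y-x}\epsilon\Big).$$
Here $\psi$ is the standard mollifier, and $\phi\ge0$ is smooth with support in a fixed compact subset of $V$. By Lemma \ref{creg}(ii), as $\epsilon\to0$ the left side tends to
$$\int\phi(y)\Big[\int(g(y)z)_i\,(g(y)z)_j\,\psi(z)\,dz\Big]dT^{ij}(y)\ \ge\ \frac1C\int\phi\;d(\tr T).$$
The right side equals
$$-\iint\Big[\Psi\,Y\zeta+\big(\Psi\,\Delta_yc+\Psi+Kd^2\big)\,\zeta\Big]\rho(y)\,dx\,dy .$$
On the support of $\zeta$ we have $|\Psi|+d^2\le C\epsilon^2$, $|Y|\le C\epsilon$ and $|\Delta_yc|\le\Lambda$. So the right side is at most $C\int\phi\,dy+C\epsilon\int|\partial\phi|\,dy$, with $C$ independent of $\phi$. Therefore $\tr T\le C\,dy$ locally. As $T$ is positive semidefinite, $\Ric_f\in L^\infty_{loc}$.

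\smallskip
{\bf (iii) Regularity.}
We argue as is usual in harmonic coordinates \cite{DK}. By \eqref{identity},
\begin{equation}\label{elliptic}
\tfrac12\Delta g^{ij}=\langle\Hess u^i,\Hess u^j\rangle+\Ric_f(\nabla u^i,\nabla u^j)\in\cW^0 .
\end{equation}
Proposition \ref{chart}(c) gives $g\in\cW^2$. Harmonicity of the chart means
\begin{equation}\label{weight}
g^{ij}\partial_i\log\rho=-\partial_ig^{ij}.
\end{equation}
So $\rho$ and $f$ belong to $\cW^2$ as well. The components of any other such chart solve $g^{ij}\partial_{ij}w=0$, an equation with $\mathcal C^{1,\alpha}$-coefficients. Hence they are of class $\mathcal C^{3,\alpha}$ \cite[Theorem 9.19]{GT}. By Proposition \ref{chart}(b), the $d$-length and the $g$-length of Lipschitz curves agree. Since $X$ is geodesic, $d$ is locally the distance of $g$, and globally so if $X_0=X$. This proves the first assertion.

\smallskip
{\bf (iv) The formula.}
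Let $V'$ be a ball around $o$ of radius less than $\frac12$, so small that all geodesics between its points stay in a compact subset of $V$. Let $\gamma$ be such a geodesic from $x$ to $y$, of length $\ell$. The function $c$ is $\mathcal C^1$ and $c(x,\gamma^a)=\frac12a^2\ell^2$. Thus $\langle Y,\dot\gamma^a\rangle=a\ell^2=|Y|\,|\dot\gamma^a|$, which forces
$$Y(x,\gamma^a)=a\,\dot\gamma^a\qquad\text{for a.e. }a.$$
For the mollifications $\Psi_\epsilon$ and $0<b<1$ it follows that
$$\Psi_\epsilon(x,y)-\frac1b\Psi_\epsilon(x,\gamma^b)=\int_b^1(Y\Psi_\epsilon-\Psi_\epsilon)(x,\gamma^a)\,\frac{da}{a^2}.$$
By \eqref{transport} and step (ii), $Y\Psi\in\cW^0$. So \eqref{commutator} and the last statement of (T1) allow us to let $\epsilon\to0$ in $L^1(V'\times V')$. For a.e.\ $(x,y)$ we obtain
$$\Psi(x,y)-\frac1b\Psi(x,\gamma^b)=\int_b^1\Big[\Ric_f(\dot\gamma^a,\dot\gamma^a)+\frac1{a^2}|\sB-\sS|^2(x,\gamma^a)\Big]da .$$
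By Lemma \ref{creg}(iii) and (T1), $|\Psi(x,\gamma^b)|\le Cb^2$ for a.e.\ $(x,y)$. Letting $b\to0$ along a sequence proves \eqref{exact}.

\smallskip
{\bf (v) The sharp upper bound.}
Write $\mathsf R(z)$ for the coefficient matrix of $\Ric_f$ at $z$. Almost every $x\in V'$ is a Lebesgue point of $\mathsf R$ and satisfies \eqref{exact} for a.e.\ $y\in V'$. Fix such an $x$. Then, for a.e.\ $y$,
\begin{equation}\label{mean}
\Ric_f(\gamma_{xy})\le\vartheta^+(x,y)\le\vartheta^*(x)+o(1)\qquad(y\to x).
\end{equation}
The vector $e(y)=(y-x)/d(x,y)$ is the mean over $a$ of the vectors $\dot\gamma_{xy}^a/d(x,y)$. By Proposition \ref{chart}(b), these vectors and their mean all have $g(x)$-norm $1+o(1)$. Hence
$$\int_0^1\big|\dot\gamma^a_{xy}/d(x,y)-e(y)\big|^2da\to0\qquad(y\to x).$$
For fixed $a>0$, the mean of $|\mathsf R(\gamma_{xy}^a)-\mathsf R(x)|$ over $y\in B_\epsilon(x)$ is, by (T1), at most $Ca^{-N}$ times the mean of $|\mathsf R-\mathsf R(x)|$ over $B_\epsilon(x)$. So it tends to $0$ with $\epsilon$. Since $\mathsf R$ is bounded, dominated convergence shows that the mean of
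$$\big|\Ric_f(\gamma_{xy})-\mathsf R(x)e(y)\cdot e(y)\big|$$
over $y\in B_\epsilon(x)$ tends to $0$ as well. Now fix a $g(x)$-unit vector $e$ and a neighborhood of it. The points $y$ with $e(y)$ in that neighborhood fill a fraction of $B_\epsilon(x)$ which stays bounded away from $0$. Thus \eqref{mean} implies $\mathsf R(x)e\cdot e\le\vartheta^*(x)$. Together with step (i), this proves the second assertion.
\end{proof}

\subsection{Einstein Spaces and Solitons}

\begin{proof}[Proof of Corollary \ref{corB}]
(i) Assume RCD$(K,\infty)$ and $\vartheta^*\le K$. Then $X_0=X$, and \eqref{bochner} holds with this $K$. By Theorem \ref{thmB} and step (i) of its proof, $\Ric_f=K\cdot g$ a.e. Now \eqref{elliptic} expresses $g^{kl}\partial_{kl}g^{ij}$ as a smooth function of $g$ and $\partial g$. By \cite[Theorem 9.19]{GT}, $g\in\mathcal C^{k,\alpha}$ implies $g\in\mathcal C^{k+1,\alpha}$ for each $k\ge1$. So $g$ is smooth. The transition maps are then smooth, and so is $f$ by \eqref{weight}.

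Conversely, $\Ric_f=K\cdot g$ implies RCD$(K,\infty)$, and Corollary \ref{corA} gives $\vartheta^*=K$.

(ii) Recall from \cite{EKS} that a complete smooth weighted manifold of dimension $n$ satisfies RCD$(K,N)$ if and only if $n\le N$ and
$$\Ric_f-\frac1{N-n}\,df\otimes df\ge K\cdot g ,$$
where $f$ is required to be constant if $n=N$. In our case $n\le N$ holds by assumption. Given $\Ric_f=K\cdot g$, the condition says exactly that $f$ is constant. So the claim follows from (i).
\end{proof}

\begin{remark}
In Theorem \ref{thmB}, the regularity of $g$ and $f$ cannot be raised to $\mathcal C^2$. Take $X=\R$ with a compactly supported weight $f\in\mathcal C^{1,1}\setminus\mathcal C^2$. This is an RCD$(K,2)$-space for some $K$. The mean of $\hat P_t\delta_x$ is $x-tf'(x)+o(t)$, and $W$ dominates the distance of the means. So $\vartheta^*\le\mathrm{Lip}(f')$. But in the harmonic coordinate $\int e^f$, neither $f$ nor $g^{11}=e^{2f}$ is $\mathcal C^2$.

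Nor can $\vartheta^+$ be replaced by $\vartheta^\flat$ in the definition of $X_0$, since $\vartheta^\flat$ vanishes on two-dimensional cones \cite{St}. Finally, we do not claim a converse to Theorem \ref{thmB} for $W^{2,p}$-manifolds with bounded Ricci tensor.
\end{remark}

\end{document}
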